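# Sharp bounds in the stable regularity lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** Malliaris and Pillay proved a regularity lemma, without bounds, for stable graphs and arbitrary Keisler measures. We show that for graphs with no half graph of height $k$, the optimal number of parts in their theorem is $\Theta_k(\varepsilon^{-(k-1)}\log(1/\varepsilon))$. For large finite graphs it is $\Theta_k(\varepsilon^{-(k-1)})$, and for equipartitions it is $\Theta_k(\varepsilon^{-k})$. In earlier bounds the exponent was exponential in $k$. We also show that such graphs have Littlestone dimension $O(k^2\log k)$, improving Hodges' exponential bound of 1981.

## 1. Introduction

Let $R\subseteq V\times W$ be a bipartite graph, identified with its indicator function. A *$k$-ladder* consists of $a_1,\dots,a_k\in V$ and $b_1,\dots,b_k\in W$ with $R(a_i,b_j)=1$ if and only if $i\le j$. The graph is *$k$-stable* if it has no $k$-ladder. Its transpose is then $k$-stable too. Throughout, $k\ge2$ and $\log=\log_2$.

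Put $R_b=\{a:R(a,b)=1\}$. A *$\Delta$-set* is a finite Boolean combination of sets $R_b$. The *$\Delta^*$-sets* in $W$ are defined dually. A *measure* on $V$ (on $W$) is a finitely additive probability measure on an algebra containing the $\Delta$-sets (the $\Delta^*$-sets). Keisler measures are examples.

Given measures $\mu,\nu$, call a pair $A\subseteq V$, $B\subseteq W$ of sets of positive measure *$\varepsilon$-pure* if for some $t\in\{0,1\}$ both of the following hold:

- every $a\in A$ outside a set of measure at most $\varepsilon\mu(A)$ satisfies $\nu\{b\in B:R(a,b)\ne t\}\le\varepsilon\nu(B)$;
- every $b\in B$ outside a set of measure at most $\varepsilon\nu(B)$ satisfies $\mu\{a\in A:R(a,b)\ne t\}\le\varepsilon\mu(A)$.

For countably supported measures, a pair is *$\varepsilon$-homogeneous* if its edge density is at most $\varepsilon$ or at least $1-\varepsilon$. An $\varepsilon$-pure pair is $2\varepsilon$-homogeneous.

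Following [MS], a set $A\subseteq V$ of positive measure is *$\varepsilon$-good*, with *pattern* $p:W\to\{0,1\}$, if
$$\mu\{a\in A:R(a,b)\ne p(b)\}\le\varepsilon\mu(A)\qquad\text{for all }b\in W.$$
Good subsets of $W$ are defined dually.

The *Littlestone dimension* $\operatorname{Ldim}(R)$ is the largest $D$ for which there are $a_x\in V$ ($x\in\{0,1\}^D$) and $b_\sigma\in W$ ($\sigma\in\{0,1\}^{<D}$) with $R(a_x,b_{x_1\cdots x_i})=x_{i+1}$ for all $0\le i<D$. The *VC-dimension* of $R$ is that of the family $\{R(a,\cdot):a\in V\}$. If $R$ is $k$-stable, its VC-dimension is at most $k-1$.

### Previous results

Malliaris and Pillay [MP, Theorem 1.1] proved that a stable graph with Keisler measures has finite definable partitions of $V$ and $W$ in which all pairs are $\varepsilon$-pure. They gave no bound on the number of parts.

For large finite $k$-stable graphs, Malliaris and Shelah [MS] had obtained equipartitions with all pairs $\varepsilon$-homogeneous and $O_k(\varepsilon^{-(2^{k+1}-2)})$ parts (see [CT1, Theorem 1.3] for this form). Their method was extended to general measures and hypergraphs by Chernikov and Starchenko [CS], and to real-valued functions by Conant and Terry [CT1].

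The best bounds are due to Coregliano and Jeronimo [CJ] and are stated in terms of $\ell=\operatorname{Ldim}(R)$. Equipartitions into $\varepsilon$-good sets need $(1+o(1))\varepsilon^{-\ell-1}$ parts in the worst case. Without equitability, the answer lies between $(1-o(1))\varepsilon^{-\ell}$ and $(1+o(1))\varepsilon^{-\ell}\ln(1/\varepsilon)$.

To pass from $\ell$ to $k$ one uses Hodges' bound $\ell\le 2^{k+1}-3$ [Ho], which is still the one quoted in [CT2, HL]. The resulting exponent of $1/\varepsilon$ is exponential in $k$.

### New results

**Theorem A.** Let $R$ be $k$-stable and $0<\varepsilon<1/2$. In each setting below there are partitions of $V$ and $W$ in which all pairs are $\varepsilon$-pure.

1. For arbitrary measures $\mu,\nu$, each side needs at most $2^{O(k^4)}\varepsilon^{-(k-1)}\log(1/\varepsilon)$ parts, and the parts can be taken to be $\Delta$-sets and $\Delta^*$-sets.
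2. For counting measures on finite sets with $|V|,|W|\ge n_0(k,\varepsilon)$, each side needs at most $2^{O(k^4)}\varepsilon^{-(k-1)}$ parts, not necessarily definable.
3. In the setting of (2), there are equipartitions with at most $2^{O(k^4)}\varepsilon^{-k}$ parts.

For every $k\ge2$, each of the three bounds is optimal up to a factor depending only on $k$. This remains true if the parts are arbitrary sets and the pairs need only be $\varepsilon$-homogeneous.

**Theorem B.** If $R$ is $k$-stable and has VC-dimension at most $d$, where $d\ge1$, then $\operatorname{Ldim}(R)\le44\,kd\log k$. In particular, $\operatorname{Ldim}(R)\le 44k^2\log k$.

If the transpose of $R$ has Littlestone dimension $\ell^*\ge1$, then $R$ is $2^{\ell^*+1}$-stable [Ho]. So Theorem B gives $\operatorname{Ldim}(R)=O(\ell^*4^{\ell^*})$, improving the bound $\frac32\cdot9^{\ell^*}$ of [HL].

We also close the logarithmic gap of [CJ] for large graphs.

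**Theorem C.** If $\operatorname{Ldim}(R)\le\ell$ with $\ell\ge1$, and $V$ is finite with $|V|\ge n_0(\ell,\varepsilon)$, then $V$ has a partition into $O_\ell(\varepsilon^{-\ell})$ sets that are $\varepsilon$-good for the counting measure.

Finally, the Erdős–Hajnal property of stable graphs [MS] holds with an exponent of the right order.

**Corollary D.** Every $n$-vertex graph with $k$-stable edge relation has a clique or independent set of size at least $2^{-O(k^3)}n^{1/k}$. The exponent cannot be raised above $6/k$.

We do not claim that the factor $2^{O(k^4)}$ or the bound in Theorem B is optimal.

A Littlestone tree says nothing about how a leaf relates to the nodes off its own branch. Section 2 shows that if these relations are constant on each subtree hanging off a branch, then a tree of depth $n$ contains an $n$-ladder. Section 3 produces such trees by random sampling. Sections 4 and 5 deduce the upper bounds, and Section 6 proves the lower bounds.

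## 2. Ladders in coherent trees

Consider the tree $\{0,1\}^{\le n}$. Its *leaves* are the strings of length $n$, and the other strings are *internal nodes*. If $v$ is not a prefix of $v'$, let $\pi(v,v')$ be the shortest prefix of $v$ that is not a prefix of $v'$.

Let $M(w,u)$ be a $0/1$ matrix indexed by leaves $w$ and internal nodes $u$. Call $M$ *coherent* if $M(w,u)$ depends only on $u$ and $\pi(w,u)$. In that case column $u$ is constant on the leaves below $u0$, and also on those below $u1$. Say that $u$ *splits* if these two constants differ.

An *ordering* chooses, at each internal node, which child comes first. It induces a linear order on the leaves. A splitting node $u$ is a *cut* of the ordering if $\{w:M(w,u)=1\}$ is an initial segment.

The last leaf $w(u)$ of this segment is the last leaf below the first child of $u$. Thus $u$ is the longest common prefix of $w(u)$ and its successor, and distinct cuts have distinct $w(u)$. If cuts $u_1,\dots,u_m$ are listed so that $w(u_1)<\dots<w(u_m)$, then
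$$M(w(u_i),u_j)=1\iff i\le j.\tag{1}$$

**Lemma 2.1.** If $M$ is coherent and every internal node splits, then some ordering has at least $n$ cuts. Hence $M$ contains an $n$-ladder.

*Proof.* We prove a stronger statement by induction on $n$. Colour the internal nodes with finitely many colours, and let $m(c)$ be the maximum, over orderings, of the number of cuts of colour $c$. We claim that $\sum_c m(c)\ge n$. This is trivial for $n=0$.

Let $T_0,T_1$ be the two subtrees below the root. By coherence, the column of an internal node $u\in T_e$ has a constant value $t$ on the leaves of $T_{1-e}$. If $u$ has colour $c$, give it the new colour $(c,t)$. Let $m_e(c,t)$ be the corresponding maximum within $T_e$. By induction, $\sum_{c,t}m_e(c,t)\ge n-1$ for $e=0,1$.

If $T_0$ comes first, then cuts of $T_0$ with $t=0$ and cuts of $T_1$ with $t=1$ are cuts of the whole tree. The two subtrees can be ordered independently. The same holds with the subtrees exchanged, so
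$$m(c)\ge m_0(c,0)+m_1(c,1),\qquad m(c)\ge m_0(c,1)+m_1(c,0).$$
The root is a cut in exactly one of these two arrangements. So for the colour of the root, one of the two inequalities improves by $1$. Summing gives $2\sum_c m(c)\ge2(n-1)+1$. Since $\sum_c m(c)$ is an integer, it is at least $n$. ∎

A sum over two colour classes is also used, for a different purpose, in the path lemma of [HL].

## 3. Finding coherent trees

### 3.1. A sampling procedure

We use Haussler's packing theorem [Ha]. Let $\mathcal F\subseteq\{0,1\}^W$ have VC-dimension at most $d$, where $d\ge1$. Let $\lambda$ be a finitely supported probability measure on $W$, and let $0<\theta\le1$. If any two members of $\mathcal F$ differ on a set of $\lambda$-measure at least $\theta$, then
$$|\mathcal F|\le e(d+1)(2e/\theta)^d\le(30/\theta)^d.$$
The use of packing bounds to build regularity partitions comes from [LS, FPS].

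Suppose $R$ has VC-dimension at most $d$. Let $\Omega$ be a finite set. Suppose each $x\in\Omega$ carries a vertex $a_x\in V$ and a list $\Lambda_x$ of $L$ elements of $W$, with repetitions allowed. Say that $a,a'\in V$ *disagree at* $z\in\Omega$ if $R(a,b)\ne R(a',b)$ for some $b$ in $\Lambda_z$. Fix $0<\delta<1$ and put
$$K=(30L/\delta)^d.$$

Every nonempty $C\subseteq\Omega$ can be partitioned into at most $K$ *clusters*, each with a *centre* $c\in V$, so that every $x$ in a cluster with centre $c$ satisfies
$$\Pr_{z\in C}\,[a_x\text{ and }c\text{ disagree at }z]\le\delta,\tag{2}$$
where $z$ is uniform in $C$. To see this, let $\lambda$ be the law of a uniformly random entry of $\Lambda_z$. Take as centres a maximal set of vertices whose rows pairwise differ on $\lambda$-measure at least $\delta/L$. Assign each $x$ to a centre whose row differs from that of $a_x$ on measure less than $\delta/L$. A union bound over the $L$ entries gives (2). Fix such a clustering for every $C$.

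Let $\mathcal P_0=\{\Omega\},\mathcal P_1,\dots,\mathcal P_n$ be partitions of $\Omega$ such that each cell of $\mathcal P_{i+1}$ lies in one cluster of a cell of $\mathcal P_i$. The cell inherits the centre of that cluster.

Define random cells $C_v\in\mathcal P_{|v|}$ for $v\in\{0,1\}^{\le n}$ as follows. Start with $C_\emptyset=\Omega$. Given $C_u$, choose $y_{u0},y_{u1}$ independently and uniformly from $C_u$, using fresh randomness. Let $C_{ue}$ be the cell of $\mathcal P_{|u|+1}$ containing $y_{ue}$, and let $c_{ue}$ be its centre.

Choosing a cell with probability proportional to its size, and then a uniform point in it, gives a uniform point. So, conditionally on $C_u$, the point $y_v$ is uniform in $C_u$ for every $v$ properly extending $u$. In particular, $\Pr[C_v=C]=|C|/|\Omega|$ for $C\in\mathcal P_{|v|}$.

**Lemma 3.1.** If neither of $v,v'$ is a prefix of the other, then $a_{y_v}$ and $c_{\pi(v,v')}$ disagree at $y_{v'}$ with probability at most $\delta$.

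*Proof.* Let $u$ be the longest common prefix of $v$ and $v'$. Given $C_u$, the points $y_v,y_{v'}$ are independent and uniform in $C_u$. Also, $c_{\pi(v,v')}$ is the centre of the cluster of $C_u$ containing $y_v$. Condition on $C_u$ and $y_v$, and apply (2). ∎

### 3.2. A rank that is at most $k-1$

A *decision tree* is a finite rooted tree in which each internal node has a label $b\in W$ and two children, corresponding to $R(a,b)=0$ and $R(a,b)=1$. It divides any $A\subseteq V$ into *pieces*, one for each leaf, some possibly empty.

For $N\ge2$ we define a variant $\rho_N$ of Shelah's local ranks:

- $\rho_N(A)\ge0$ if $A\ne\emptyset$, and $\rho_N(\emptyset)=-1$;
- $\rho_N(A)\ge j+1$ if some decision tree with exactly $N$ leaves divides $A$ into pieces that all have $\rho_N\ge j$.

This rank is monotone in $A$, and $\rho_2(V)=\operatorname{Ldim}(R)$. Grouping levels shows that $\rho_2(V)\ge sj$ implies $\rho_{2^s}(V)\ge j$.

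**Theorem 3.2.** If $R$ is $k$-stable and $N=2^{6k^3}$, then $\rho_N(V)\le k-1$. In particular, $\operatorname{Ldim}(R)<6k^4$.

*Proof.* Suppose $\rho_N(V)\ge k$. Then there are nonempty sets $A_\sigma$, for $\sigma\in[N]^{\le k}$, such that for $|\sigma|<k$ a decision tree divides $A_\sigma$ into $A_{\sigma1},\dots,A_{\sigma N}$.

We attach short lists to these pieces by the standard heavy–light device. At each internal node of each decision tree, declare one child *light*, choosing one that has at most half of the leaves below that node. The list of $\sigma j$ consists of the labels of the nodes where its path, in the tree dividing $A_\sigma$, moves to the light child. This list has at most $\log N=6k^3$ entries.

For $j\ne j'$, consider the label $b$ of the node where the two paths part. It belongs to the list of $\sigma j$ or to that of $\sigma j'$. It also *separates* the two pieces: $R(\cdot,b)$ is constant on $A_{\sigma j}$ and on $A_{\sigma j'}$, with different values.

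Let $\Omega=[N]^k$. For $x\in\Omega$ choose $a_x\in A_x$. Let $\Lambda_x$ be the concatenation of the lists of the nonempty prefixes of $x$, padded to length $L=6k^4$. Apply Section 3.1 with $n=k$, $d=k-1$ and $\delta=4^{-k}/2$. Since $k\le2^{k-1}$,
$$K=(360k^44^k)^{k-1}\le2^{(6k+5)(k-1)},\qquad (2K)^k\le2^{6k^3-6k}\le N/2.$$

Obtain $\mathcal P_{i+1}$ by dividing each cell of $\mathcal P_i$ into its clusters, and then dividing each cluster according to coordinate $i+1$. Thus $|\mathcal P_i|\le(KN)^i$, and the first $i$ coordinates are constant on each cell of $\mathcal P_i$. For $|u|=i<k$, the probability that $y_{u0}$ and $y_{u1}$ agree in coordinate $i+1$ is at most
$$\sum_{C\in\mathcal P_i}\frac{|C|}{N^k}\cdot\frac{N^{k-i-1}}{|C|}\le\frac{K^i}{N}.$$
The sum of these probabilities over all internal $u$ is at most $(2K)^k/N\le1/2$. There are fewer than $4^k$ ordered pairs of distinct leaves. So by Lemma 3.1 there is an outcome in which:

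(a) for every internal $u$, the points $y_{u0},y_{u1}$ differ in coordinate $|u|+1$;

(b) for all distinct leaves $w,w'$, the vertices $a_{y_w}$ and $c_{\pi(w,w')}$ do not disagree at $y_{w'}$.

Fix this outcome and an internal node $u$. By (a), the members of $C_{u0}$ extend some $\sigma j$ and those of $C_{u1}$ extend $\sigma j'$, where $|\sigma|=|u|$ and $j\ne j'$. Choose $b_u$ from one of the two lists so that it separates $A_{\sigma j}$ and $A_{\sigma j'}$. Then $b_u$ occurs in $\Lambda_{y_{w'}}$ for some leaf $w'$ below $u$.

Put $M(w,u)=R(a_{y_w},b_u)$. Column $u$ takes two different constant values below $u0$ and below $u1$. If $w$ is not below $u$, then $\pi(w,w')=\pi(w,u)$, so (b) gives $M(w,u)=R(c_{\pi(w,u)},b_u)$. Hence $M$ is coherent and every internal node splits. Lemma 2.1 gives a $k$-ladder in $R$, a contradiction. ∎

### 3.3. Proof of Theorem B

We now use a much larger $\delta$, and handle the resulting errors by choosing the ordering at random.

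Let $D=\operatorname{Ldim}(R)$. We may assume $D\ge1$, and $D<6k^4$ by Theorem 3.2. Take a Littlestone tree of depth $D$, with leaf vertices $a_x$ for $x\in\Omega=\{0,1\}^D$. Let $\Lambda_x$ list the $D$ labels on the path to $x$. Apply Section 3.1 with
$$n=2k,\qquad\delta=\frac1{4n^3},\qquad K=(960Dk^3)^d.$$
Let $\mathcal P_{i+1}$ consist of the clusters of the cells of $\mathcal P_i$, so that $|\mathcal P_i|\le K^i$.

It suffices to prove $2^D<K^n/\delta$. Indeed, $960Dk^3\le k^{20}$ and $1/\delta=32k^3\le k^8$, so this gives
$$D<40kd\log k+8\log k\le44kd\log k.$$
Suppose instead that $K^n/2^D\le\delta$.

For an internal node $u$ of the sampled tree, let $\hat b_u$ be the label of the Littlestone tree at which the paths to $y_{u0}$ and $y_{u1}$ part. If $y_{u0}=y_{u1}$, use the root label. In either case $\hat b_u$ occurs in both $\Lambda_{y_{u0}}$ and $\Lambda_{y_{u1}}$. The matrix
$$M(w,u)=R(c_{\pi(w,u)},\hat b_u)$$
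is coherent by definition. Call the entry $(w,u)$ *wrong* if $M(w,u)\ne R(a_{y_w},\hat b_u)$. Some child $v'$ of $u$ is not a prefix of $w$, and it satisfies $\pi(w,v')=\pi(w,u)$. By Lemma 3.1, each entry is wrong with probability at most $\delta$.

Next, $\Pr[y_{u0}=y_{u1}]=|\mathcal P_{|u|}|/2^D\le\delta$. If these points differ, then $\hat b_u$ distinguishes $a_{y_{u0}}$ from $a_{y_{u1}}$. Applying Lemma 3.1 to $(u0,u1)$ and $(u1,u0)$ shows that $u$ splits with probability at least $1-3\delta$.

Choose an ordering uniformly at random, independently of the samples. A splitting node $u$ is a cut exactly when one prescribed choice is made at each of its $|u|+1$ prefixes. At $u$, the child with value $1$ must come first. At each proper prefix, the child leading away from $u$ must come first if column $u$ equals $1$ below it, and last otherwise. So the expected number of cuts is at least
$$\sum_{i<n}2^i\,2^{-i-1}(1-3\delta)=k(1-3\delta).$$

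Call an ordered pair $(u,u')$ of cuts, possibly equal, *bad* if the entry $(w(u),u')$ is wrong. Fix the samples, a leaf $w$, a proper prefix $u$ of $w$, and an internal node $u'$. Let $j$ be the number of prefixes of $u'$ that are not prefixes of $w$.

The event that $u$ is a cut with $w(u)=w$ prescribes the choice at all $n$ proper prefixes of $w$. The event that $u'$ is also a cut prescribes $j$ further choices. So together they have probability at most $2^{-n-j}$.

For fixed $w$, there are $n$ nodes $u'$ with $j=0$, and at most $n2^{j-1}$ for each $1\le j<n$. Hence $\sum_{u'}2^{-j}\le n^2$. Whether $(w,u')$ is wrong depends only on the samples. Summing over $w$, $u$ and $u'$, the expected number of bad pairs is at most
$$2^n\cdot n\cdot2^{-n}n^2\cdot\delta=1/4.$$

Delete the first member of every bad pair. The expected number of remaining cuts is at least $k-3k\delta-1/4>k-1$, so in some outcome at least $k$ remain. By (1), the vertices $a_{y_{w(u)}}$ and $\hat b_u$ of these cuts give a $k$-ladder in $R$, a contradiction. ∎

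## 4. Partitions for arbitrary measures

We adapt the extraction of good sets in [MS] to the rank $\rho_N$.

**Lemma 4.1.** Let $\mu(A)>0$, $\rho_N(A)\le r$ and $0<\eta\le1$. There is a $\Delta$-set $X$ such that $A\cap X$ is $\eta$-good and $\mu(A\cap X)\ge N^{-r-1}\eta^r\mu(A)$.

*Proof.* We use induction on $r$. Grow a decision tree from a single leaf, dividing a piece of $A$ by some $R_b$ whenever both halves have rank at least $r$. The process stops with fewer than $N$ pieces, since otherwise $\rho_N(A)\ge r+1$.

Some piece $A'$ has $\mu(A')\ge\mu(A)/N$. If $A'$ is $\eta$-good, we are done. Otherwise some $R_b$ divides $A'$ into two sets of measure greater than $\eta\mu(A)/N$. Since the process stopped, one of them has rank less than $r$. It is nonempty, so $r\ge1$, and the induction hypothesis applies to it. ∎

The next lemma is the usual symmetry argument of stability theory. It needs no product measure.

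**Lemma 4.2.** Let $R$ be $k$-stable and $k\eta<1/2$. If $A\subseteq V$ and $B\subseteq W$ are $\eta$-good, then $(A,B)$ is $k\eta$-pure.

*Proof.* Let $p$ and $p'$ be the patterns of $A$ and $B$. Put $A_t=\{a\in A:p'(a)=t\}$ and $B_t=\{b\in B:p(b)=t\}$. Call a subset of $A$ *small* if it is contained in a measurable set of measure at most $k\eta\mu(A)$, and similarly for $B$.

Suppose neither $A_1$ nor $B_0$ is small. Choose $a_1,b_1,\dots,a_k,b_k$ in turn, with $a_i\in A_1$ adjacent to none of $b_1,\dots,b_{i-1}$, and $b_i\in B_0$ adjacent to all of $a_1,\dots,a_i$. This is possible because each requirement excludes a set of relative measure at most $\eta$. The result is a $k$-ladder.

So $A_1$ or $B_0$ is small. By symmetry, $B_1$ or $A_0$ is small. But $A_0,A_1$ are not both small, and neither are $B_0,B_1$. Hence for some $t$ both $A_{1-t}$ and $B_{1-t}$ are small. This $t$ witnesses purity. ∎

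**Proof of the upper bound in Theorem A(1).** Put $N=2^{6k^3}$, $\eta=\varepsilon/k$ and $\theta=N^{-k}(\eta/2)^{k-1}$. By Theorem 3.2 and Lemma 4.1, we can repeatedly remove from $V$ an $(\eta/2)$-good $\Delta$-set holding at least a $\theta$ fraction of the remaining measure. Stop when the remainder has measure at most $\eta\theta/2$. The number of steps is at most
$$\left\lceil\theta^{-1}\ln\frac2{\eta\theta}\right\rceil\le2^{O(k^4)}\varepsilon^{-(k-1)}\log(1/\varepsilon).$$
Add the remainder to the first set. That set has measure at least $\theta$, so the union is $\eta$-good. Do the same on $W$, and apply Lemma 4.2. ∎

**Proof of Corollary D.** Put $N=2^{6k^3}$ and $\eta=Nn^{-1/k}$. We find a clique or independent set of size at least $1/(2(k+1)\eta)$. This is trivial unless $k\eta<1/2$.

In that case Lemma 4.1 gives an $\eta$-good set $A$ with $|A|\ge N^{-k}\eta^{k-1}n=1/\eta$. Apply Lemma 4.2 to $(A,A)$. In the graph or in its complement, at least $|A|/2$ vertices of $A$ have at most $k\eta|A|$ neighbours in $A$. Greedy selection gives an independent set there of size at least
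$$\frac{|A|/2}{k\eta|A|+1}\ge\frac1{2(k+1)\eta}.$$

For the last assertion, put $s=\lceil k/2\rceil$. A $k$-ladder contains $K_{s,s}$. By first moment estimates, with high probability $G(n,n^{-3/s})$ contains no $K_{s,s}$ and has independence number $O(n^{3/s}\log n)$. ∎

## 5. Removing the logarithm for finite graphs

In this section $V$ is finite and carries the counting measure. We start from singletons and merge parts fractionally.

**Proposition 5.1.** Let $\rho_N(V)\le r$ with $r\ge1$, and let $0<\eta<1/((r+1)N)$. Put
$$H=8N^{r+1}(16r/\eta)^r.$$
If $|V|$ is sufficiently large in terms of $N,r,\eta$, then $V$ has a partition into at most $H$ sets that are $3\eta$-good. It also has an equipartition into $\lceil H/\eta\rceil$ such sets.

*Proof.* A *weight* is a nonzero function $f:V\to[0,1]$. Its *mass* is $|f|=\sum_af(a)$. It is *$\zeta$-good* with pattern $p$ if, for every $b$, the sum of $f(a)$ over those $a$ with $R(a,b)\ne p(b)$ is at most $\zeta|f|$. Scaling preserves this property. A *fractional partition* is a list of weights summing to the constant function $1$.

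*Step 1: patterns have bounded rank.* This observation adapts one from [MS, MM]. Let $f_1,\dots,f_m$ be $\eta$-good with patterns $p_1,\dots,p_m$. Define $R'(i,b)=p_i(b)$ on $[m]\times W$. We claim that $\rho_N([m])\le r$ for $R'$.

Otherwise there is a decision tree, made of $r+1$ layers of $N$-leaf trees, each of whose paths is followed by some $p_i$. A path makes at most $(r+1)N<1/\eta$ queries. By a union bound with respect to $f_i$, some $a\in V$ follows the same path. So $\rho_N(V)\ge r+1$, a contradiction.

*Step 2: one round of merging.* Suppose $f_1,\dots,f_m$ is a fractional partition into $\zeta$-good weights, with $\zeta\le\eta$ and $m>H$. Put
$$\gamma=\gamma(m)=(8N^{r+1}/m)^{1/r}<\frac{\eta}{16r}.$$
We construct a fractional partition into at most $7m/8$ weights that are $(\zeta+2\gamma)$-good.

By Step 1 and Lemma 4.1, every subset of $[m]$ of size at least $m/2$ contains a set that is $\gamma$-good for $R'$ and has size at least $N^{-r-1}\gamma^rm/2=4$. So we can choose disjoint such sets $I$ covering at least $m/2$ indices.

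For each $I$, let $h$ be the $\lceil|I|/2\rceil$-th smallest of the masses $|f_i|$, $i\in I$. Put
$$g_i=\min(1,h/|f_i|)\,f_i,\qquad g=\sum_{i\in I}g_i.$$
Then $|g_i|\le h$ and $|g|\ge h|I|/2$. Let $p$ be the pattern of $I$. For each $b$, at most $\gamma|I|$ indices in $I$ have $p_i(b)\ne p(b)$. So the $g$-mass of $\{a:R(a,b)\ne p(b)\}$ is at most
$$\zeta|g|+\gamma|I|h\le(\zeta+2\gamma)|g|.$$

Replace the weights $f_i$, $i\in I$, by $g$ and the nonzero differences $f_i-g_i$. Each difference is a multiple of $f_i$, and at least $|I|/2$ of them vanish. So the number of weights drops by at least $|I|/2-1\ge|I|/4$. Over all $I$, it drops by at least $m/8$.

*Step 3: iteration.* Start with the indicators of singletons, which are $0$-good, and repeat Step 2 while $m>H$. Successive values of $\gamma(m)$ grow by a factor of at least $(8/7)^{1/r}$, and each value used is below $\eta/(16r)$. Since $1-(7/8)^{1/r}\ge1/(8r)$, the accumulated error never exceeds
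$$2\cdot\frac{\eta}{16r}\cdot8r=\eta.$$
So Step 2 always applies. We end with a fractional partition into at most $H$ weights, all $\eta$-good.

*Step 4: adjusting the masses.* For the first assertion, add every weight of mass less than $\eta|V|/H^2$ to the heaviest weight, whose mass is at least $|V|/H$. All weights are now $2\eta$-good and have mass at least $\eta|V|/H^2$.

For the second assertion, put $t=\lceil H/\eta\rceil$. From each weight of Step 3, cut off as many scalar multiples of mass $(1-\eta)|V|/t$ as possible. This gives at least $t/(1-\eta)-H\ge t$ pieces. Keep $t$ of them, and add to each a $1/t$ share of everything left over. We obtain a fractional partition into $t$ weights that are $2\eta$-good and have mass $|V|/t$.

*Step 5: random rounding, as in [MS].* In either case, put each $a\in V$ in part $i$ with probability $f_i(a)$, independently.

The sets $R_b$ cannot shatter $N^{r+1}$ points, since that would give $\rho_N(V)\ge r+1$. By the Sauer–Shelah lemma there are at most $(|V|+1)^{N^{r+1}}$ distinct sets $R_b$. Consider the sizes of the parts and of their intersections with the sets $R_b$. By Hoeffding's inequality, each deviates from its mean by more than $|V|^{2/3}$ with probability at most $2\exp(-2|V|^{1/3})$. For large $|V|$ there is therefore an outcome with no such deviation.

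In the second case, move $O(t|V|^{2/3})$ vertices to make the partition equitable. All masses are linear in $|V|$, so for large $|V|$ every part is $3\eta$-good. ∎

**Proof of the upper bounds in Theorem A(2),(3).** Apply Proposition 5.1 to both sides with $N=2^{6k^3}$, $r=k-1$ and $\eta=\varepsilon/(3kN)$. Then $H=2^{O(k^4)}\varepsilon^{-(k-1)}$ and $\lceil H/\eta\rceil=2^{O(k^4)}\varepsilon^{-k}$. Lemma 4.2 shows that all pairs are $\varepsilon$-pure. ∎

**Proof of Theorem C.** We may assume $\varepsilon<1$. Apply Proposition 5.1 with $N=2$, $r=\ell$ and $\eta=\varepsilon/(3(\ell+1))$. ∎

## 6. Lower bounds

We prove the optimality statement of Theorem A for $\varepsilon$-homogeneous partitions. The statement for pure partitions follows.

### 6.1. The examples

Put $r=k-1$, and let $\varepsilon$ be sufficiently small in terms of $r$. Put $\eta=4\varepsilon$, and let $q$ be the largest even integer with $q\le1/(8\eta)$. Let
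$$V=W=[q]^{r-1}\times I,$$
with $I$ specified below. Join $x\in V$ and $y\in W$ when their longest common prefix has odd length.

This graph is $(r+1)$-stable, by induction on the length of the strings. For length $0$ there is no edge. For positive length, the graph is a disjoint union of bipartite complements of the graph on strings one shorter. A ladder is connected, so it lies in one of these complements. Finally, a $(j+1)$-ladder $(a_i),(b_i)$ in the complement of a graph gives the $j$-ladder $a_{j+1},\dots,a_2;\ b_j,\dots,b_1$ in the graph itself.

The measures $\mu,\nu$ are product measures, uniform on the first $r-1$ coordinates. We use three choices for the last coordinate.

- **(G)** $I=\{1,2,\dots\}$, and both measures use $\omega(i)=\gamma(1-\gamma)^{i-1}$, where $\gamma=16\eta$.
- **(U)** $I=[q]$, and both measures are uniform.
- **(E)** $I=[q]$ and $\nu$ is uniform. The measure $\mu$ spreads mass $\tau=17^r/q$ evenly over one half of $I$, the *rare* values, and mass $1-\tau$ evenly over the other half.

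In (G) the measures induce Keisler measures on any saturated elementary extension, and partitions there restrict to partitions of $V$ and $W$. So this example applies in the setting of [MP].

In (U) and (E) all masses are rational. We replace each vertex by a set of twins, of size proportional to its mass. This gives arbitrarily large finite $k$-stable graphs with counting measures.

Write $V_\sigma,W_\sigma$ for the sets of vertices whose strings extend $\sigma$. Let $\mathcal A,\mathcal B$ be finite partitions of $V,W$ with all pairs $\varepsilon$-homogeneous.

### 6.2. Most parts follow a single branch

Define families $\mathcal A_\sigma$ of disjoint subsets of $V_\sigma$, starting from $\mathcal A_\emptyset=\mathcal A$. Call $A\in\mathcal A_\sigma$ *concentrated* if $\mu(A\cap V_{\sigma i})\ge(1-\eta)\mu(A)$ for some $i$. In that case put $A\cap V_{\sigma i}$ into $\mathcal A_{\sigma i}$. Define $\mathcal B_\sigma$ in the same way.

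Each original part has at most one descendant on each level. This descendant keeps at least a fraction $(1-\eta)^r\ge1/2$ of its measure. So all pairs in $\mathcal A_\sigma\times\mathcal B_\sigma$ are $\eta$-homogeneous.

Let $\alpha_s$ be the $\mu$-measure not covered by the families $\mathcal A_\sigma$ with $|\sigma|=s$. Define $\beta_s$ similarly. Then $\alpha_0=\beta_0=0$.

**Lemma 6.1.** For $s<r-1$,
$$\alpha_{s+1}\le\alpha_s+16\beta_s+\eta,\qquad\beta_{s+1}\le\beta_s+16\alpha_s+\eta.$$
In (U) and (E) the first inequality also holds for $s=r-1$.

*Proof.* We prove the first inequality; the second is symmetric. Fix $\sigma$ of length $s$, and normalise the measures on $V_\sigma$ and $W_\sigma$. Then $\nu(W_{\sigma i})=1/q$ and $\mu(V_{\sigma i})\le2/q$.

On $V_\sigma\times W_\sigma$, let $R'$ be whichever of $R$ and its complement vanishes on $V_{\sigma i}\times W_{\sigma j}$ for $i\ne j$. Each $x\in V_{\sigma i}$ is $R'$-adjacent to every $y$ whose common prefix with $x$ has length exactly $s+1$. These $y$ make up at least half of $W_{\sigma i}$ in measure.

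Let $S$ be the union of the nonconcentrated members of $\mathcal A_\sigma$. Such a member has $R'$-density less than $1-\eta$ to every member of $\mathcal B_\sigma$, and hence density at most $\eta$. So the $R'$-edges between $S$ and $\bigcup\mathcal B_\sigma$ have total mass at most $\eta\mu(S)$.

Let $\beta$ be the measure of $W_\sigma\setminus\bigcup\mathcal B_\sigma$. At most $4\beta q$ indices $i$ have more than a quarter of $W_{\sigma i}$ uncovered. The corresponding sets $V_{\sigma i}$ have total measure at most $8\beta$. Every other vertex of $V_\sigma$ has $R'$-neighbourhood of measure at least $1/(4q)$ in $\bigcup\mathcal B_\sigma$. Therefore
$$\frac{\mu(S)-8\beta}{4q}\le\eta\mu(S)\le\frac{\mu(S)}{8q},$$
which gives $\mu(S)\le16\beta$. Trimming the concentrated members loses at most a further $\eta$. Now average over $\sigma$. ∎

By induction, $\alpha_s+\beta_s\le(17^s-1)\eta/8$ for $s\le r-1$. Put $\xi=17^r\eta$. In all three cases $\alpha_{r-1}+\beta_{r-1}\le17^{r-1}\eta$, and in (U) and (E) we also have $\alpha_r\le\xi$.

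### 6.3. Counting parts

**Case (U).** Since $\xi\le1/2$, at least $q^r/2$ strings $\sigma$ of length $r$ have $\mathcal A_\sigma\ne\emptyset$. So $|\mathcal A|\ge q^r/2=\Omega_k(\varepsilon^{-(k-1)})$. This matches Theorem A(2).

**Case (E).** Since $\xi<\tau$, some string $\sigma$ of length $r$ ending in a rare value has $\mathcal A_\sigma\ne\emptyset$. So some part has measure at most $2\mu(V_\sigma)=4\tau/q^r$. In an equipartition, every part then has measure at most $8\tau/q^r$. Hence
$$|\mathcal A|\ge\frac{q^{r+1}}{8\cdot17^r}=\Omega_k(\varepsilon^{-k}).$$
This matches Theorem A(3).

**Case (G).** For at least half of the strings $\sigma\in[q]^{r-1}$, the uncovered fractions of $V_\sigma$ and $W_\sigma$ sum to at most $2\cdot17^{r-1}\eta$. Fix such a $\sigma$, and identify $V_\sigma$ and $W_\sigma$ with $(I,\omega)$. After complementing if necessary, the relation is equality.

Let $S$ and $T$ be the unions of the nonconcentrated members of $\mathcal A_\sigma$ and $\mathcal B_\sigma$. Let $Y$ and $Z$ be the sets of points at which the other members of $\mathcal A_\sigma$ and $\mathcal B_\sigma$ concentrate. Then
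$$\omega(S\cup Y)\ge1-\xi,\qquad\omega(T\cup Z)\ge1-\xi.$$
As before, a pair involving a nonconcentrated member has density at most $\eta$.

We claim that $\omega(S),\omega(T)\le4\xi$. Otherwise, by symmetry, assume $\omega(S)\ge\omega(T)$ and $\omega(S)>4\xi$. If $z\in S\cap Z$, take $A\in\mathcal A_\sigma$ containing $z$ and $B\in\mathcal B_\sigma$ concentrated at $z$. Then
$$\omega(z)^2\le\eta\,\omega(A)\omega(B)\le2\eta\,\omega(S)\omega(z),$$
so $\omega(z)\le2\eta\,\omega(S)$. Since $\sum_{j\ge i}\omega(j)=\omega(i)/\gamma$, considering the least such $z$ gives $\omega(S\cap Z)\le\omega(S)/8$. Hence
$$\omega(S\cap T)\ge\tfrac78\omega(S)-\xi\ge\tfrac12\omega(S).$$

The same tail identity gives $\omega(X)^2\le(2/\gamma)\sum_{i\in X}\omega(i)^2$ for every $X\subseteq I$. So the edges between $S$ and $T$ have mass
$$\sum_{i\in S\cap T}\omega(i)^2\ge\frac\gamma8\,\omega(S)^2=2\eta\,\omega(S)^2.$$
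But this mass is at most $\eta\,\omega(S)\omega(T)\le\eta\,\omega(S)^2$. This contradiction proves the claim.

It follows that $(1-\gamma)^{|Y|}\le1-\omega(Y)\le5\xi$, so $|Y|\ge\ln(1/(5\xi))/(2\gamma)$. Summing over the chosen strings $\sigma$,
$$|\mathcal A|\ge\frac{q^{r-1}}{4\gamma}\ln\frac1{5\xi}=\Omega_k\!\left(\varepsilon^{-(k-1)}\log(1/\varepsilon)\right).$$
This matches Theorem A(1), and completes the proof of Theorem A. ∎
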